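\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newenvironment{defin}{\medskip\noindent{\sc Definition}.}{\medskip}
\newenvironment{nota}{\medskip\noindent{\sc Notations}.}{\medskip}
\newenvironment{remk}{\medskip\noindent{\sc Remarks}.}{\medskip}

\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\vv}{\mathbf v}

\begin{document}
\title{Non-differentiable boundaries of instability zones for smooth twist maps, with any irrational rotation number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every irrational number $\omega$, we construct a $C^\infty$ symplectic twist map $f$ of the annulus with an essential invariant curve $\Gamma$ such that:
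\begin{itemize}
\item $f_{|\Gamma}$ is a Denjoy counter-example with rotation number $\omega$;
\item $\Gamma$ is not differentiable;
\item $\Gamma$ is the common boundary of two instability zones.
\end{itemize}
If $\tau$ is the Diophantine exponent of $\omega$ and $r<2\tau+1$, then $f$ can be taken arbitrarily $C^r$-close to the integrable twist. By KAM theory this is impossible for $r>2\tau+1$.
\end{abstract}

\tableofcontents

\section{Introduction}

The essential invariant curves of a symplectic twist map of the annulus\footnote{See subsection \ref{ss12} for the definitions.} confine its orbits. G.~D.~Birkhoff proved that they are Lipschitz graphs, and he studied the regions that they leave free \cite{Bi1,Bi2}.

\begin{defin}
An {\em instability zone} is an invariant open set $U$, homeomorphic to the annulus, such that every essential invariant curve in $\bar U$ lies in $\partial U$, and which is maximal with these properties.
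\end{defin}

A KAM curve is accumulated by other invariant curves, so it cannot bound such a zone. This leads one to look for irregular curves with an irrational rotation number. The following examples are known.
\begin{enumerate}
\item For every irrational rotation number, M.~Herman \cite{He1} built twist maps of class $C^{3-\varepsilon}$ with a $C^1$ invariant curve carrying a Denjoy counter-example.
\item For every irrational rotation number, M.-C.~Arnaud \cite{Ar2}, improving \cite{Ar1}, built a $C^2$ twist map, $C^2$-close to the integrable one, with a non-differentiable Denjoy curve that bounds an instability zone.
\item A.~Avila and B.~Fayad \cite{AF} built a $C^1$ twist map with a non-differentiable invariant curve on which the dynamics is minimal.
\item L.~Wang \cite{W1,W2} recently obtained $C^\infty$ twist maps with a non-differentiable Denjoy curve, which answers questions of J.~Mather. His rotation numbers form a set of measure zero and all have unbounded partial quotients. His statements concern neither instability zones nor closeness to an integrable map.
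\end{enumerate}
Arnaud asks in \cite{Ar2} whether an irrational curve that is not $C^1$ can bound an instability zone of a $C^k$ twist map with $k\geq3$. We consider a more demanding question.

\medskip\noindent{\bf Question.} {\sl Does such a boundary exist in class $C^\infty$ for every irrational rotation number? How close to the integrable map can it appear?}\medskip

Let $\tau(\omega)\in[1,+\infty]$ be the supremum of the $\tau$ such that $|q\omega-p|<q^{-\tau}$ has infinitely many integer solutions with $q\geq1$.

\begin{thm}\label{T1}
Let $\omega$ be irrational and let $1\leq r<2\tau(\omega)+1$. Every $C^r$ neighborhood of $f_0:(\theta,y)\mapsto(\theta+y,y)$ contains a $C^\infty$ symplectic twist map $f$ with an essential invariant curve $\Gamma$ such that:
\begin{itemize}
\item $f_{|\Gamma}$ is a Denjoy counter-example with rotation number $\omega$;
\item $\Gamma$ is $C^\infty$ outside the minimal Cantor set of $f_{|\Gamma}$, and is non-differentiable at a dense set of points of this Cantor set;
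\item $\Gamma$ is the upper boundary of one instability zone and the lower boundary of another.
\end{itemize}
\end{thm}

\begin{remk}
1) For every $\omega$, the golden mean included, $f$ can be taken close to $f_0$ in $C^{3-\varepsilon}$. For every Liouville number it can be taken close to $f_0$ in $C^\infty$.

2) The range of $r$ is optimal, except possibly for its endpoint. If $|q\omega-p|\geq\kappa q^{-\tau}$ for all $p$ and $q\geq 1$, with $\kappa>0$, and if $r>2\tau+1$, then every exact symplectic map that is $C^r$-close enough to $f_0$ has an invariant curve on which it is conjugated to the rotation by $\omega$ \cite{Ru}. It has no other invariant curve with this rotation number. For numbers of constant type the endpoint $r=3$ is also excluded \cite{He2}.

3) In \cite{Ar2,W1} the singular points lie in the wandering intervals, whereas ours lie on the minimal set. We do not reproduce the finer description of \cite{Ar2}, namely a single orbit of corners with explicit stable and unstable arcs. That the stable and unstable sets of $\Gamma$ meet both zones follows from Mather's theorem \cite{Ma2}.
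\end{remk}

Theorem \ref{T1} will be deduced from a uniform statement about small rotation numbers. We write $f_\varphi(\theta,y)=(\theta+y,y+\varphi(\theta+y))$.

\begin{thm}\label{T2}
There are constants $\omega_0>0$ and $C_r$ with the following property. For every irrational $\omega\in\,]0,\omega_0[$ there is $\varphi\in C^\infty(\T)$ such that $f_\varphi$ has a curve with the three properties of theorem \ref{T1}, and
$$\forall r\in\mathbb N,\qquad \|\varphi\|_{C^r}\leq C_r\,\omega^2|\log\omega|^8.$$
\end{thm}

Here is the idea of the proof. Suppose that the iterates of an interval become extremely short and then grow back. The twist along this passage is huge, so a tiny change of $\varphi$ on the first and last intervals changes the passage by an arbitrary diffeomorphism. We use this freedom to impose the next step of the continued fraction of $\omega$ and, at the same time, to create a much narrower passage. The cost of a step does not depend on the partial quotient.

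Several ingredients come from earlier work. The reduction to circle maps and the use of coverings are due to Herman \cite{He1}. Slow passages near a separatrix are used to destroy invariant curves in \cite{He1,Ma1}. Keeping $\varphi$ regular by means of two solutions of the same recurrence goes back to \cite{Ar1,Ar2}, and Wang \cite{W1} interpolates between distant times by solutions of the linearized recurrence. The equations of subsection \ref{ss33} are solved as in the anti-integrable limit of \cite{AA}. Proposition \ref{P1} is an analogue, for a wandering interval, of the mechanism by which A.~Katok and R.~Krikorian \cite{KK} obtain a separatrix that is not accumulated by invariant curves.

Our method leaves the following problems open.

\medskip\noindent{\bf Questions.} {\em 1) Can $f$ be real analytic?\\
2) Can the dynamics on a non-differentiable irrational curve of a $C^\infty$ twist map be minimal (see \cite[Question 26]{FK})?}

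\subsection{Structure of the article}
Subsection \ref{ss13} gives a criterion for a curve to bound two instability zones. In section \ref{S2} we define the configurations on which the induction runs, and we obtain a first one from the pendulum. Section \ref{S3} contains the inductive step. In section \ref{S4} we pass to the limit and prove both theorems.

\subsection{Notations and definitions}\label{ss12}

\begin{nota}
$\bullet$ $\T=\R/\Z$, and $\A=\T\times\R$ carries the form $d\theta\wedge dy$.

\noindent$\bullet$ $\Hc$ is the group of increasing homeomorphisms of $\R$ that commute with $x\mapsto x+1$. For $g\in\Hc$, $\Gamma_g\subset\A$ is the graph of $g-\Id$, and
$$\varphi_g=g+g^{-1}-2\Id.$$
This function is periodic with mean zero, and $\varphi_{g^{-1}}=\varphi_g$.

\noindent$\bullet$ The constants $C$, and those implied by $O(\cdot)$, are universal. The constants $C_r$ depend only on $r$. They may change from line to line.
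\end{nota}

\begin{defin}
A {\em twist map} is a diffeomorphism of $\A$, isotopic to the identity, whose lifts send each vertical line onto a graph over the horizontal axis, transversally to the verticals. A simple loop is {\em essential} if it is not contractible. A {\em Denjoy counter-example} is a non-minimal circle homeomorphism with an irrational rotation number.
\end{defin}

For $\varphi\in C^1(\T)$ with mean zero, $f_\varphi$ is an exact symplectic twist map. We use two classical facts \cite[Chapters I and II]{He1}.
\begin{itemize}
\item The essential invariant curves of $f_\varphi$ are the $\Gamma_g$ with $\varphi_g=\varphi$. The dynamics on $\Gamma_g$ is conjugated to that of $g$.
\item Two such curves with the same irrational rotation number are equal.
\end{itemize}
If $|\varphi_g'|\leq1$, then $g$ and $g^{-1}$ are $3$-Lipschitz, because both are increasing and their sum is $2\Id+\varphi_g$.

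\subsection{Isolated invariant curves}\label{ss13}

A compact interval $Z$ with $|Z|\leq1$ is {\em regular} for $g\in\Hc$ if, for all $k\geq0$, the map $g^k$ is $C^2$ on $Z$ and
\begin{equation}\label{Ereg}
|Z|\,|D^2g^k|\leq Dg^k\quad\text{on }Z.
\end{equation}

\begin{prop}\label{P1}
There is a universal constant $M$ with the following property. Let $g\in\Hc$ have an irrational rotation number, with $\varphi_g\in C^1$ and $|\varphi_g'|\leq1$. Let $Z^+$ be regular for $g$ and $Z^-$ regular for $g^{-1}$. Suppose that $Q\geq1$ and $x_1<x_2<x_3$ satisfy:
\begin{itemize}
\item $x_i$ and $g^Q(x_i)$ are in the open middle thirds of $Z^-$ and $Z^+$ respectively;
\item $g$ is $C^1$ near $g^j(x_i)$ for $0\leq j<Q$;
\item $Dg^Q(x_2)>M\max\{Dg^Q(x_1),Dg^Q(x_3)\}$.
\end{itemize}
Then $\Gamma_g$ is the common boundary of two instability zones of $f_{\varphi_g}$.
\end{prop}

\begin{proof}
Let $g_1>g$ satisfy $\varphi_{g_1}=\varphi_g$. Then $h:=g_1-g=g^{-1}-g_1^{-1}$. Given $z$, put $s_k=g^{-k}g_1^k(z)$ and $h_k=h(g_1^kz)$. The sequence $(s_k)$ increases, and
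\begin{equation}\label{Eh}
h_{k-1}=g^k(s_k)-g^k(s_{k-1}),\qquad h_k=g^{k-1}(s_k)-g^{k-1}(s_{k-1}).
\end{equation}
Suppose that $s_0,\dots,s_k\in Z^+$. By Cauchy's mean value theorem, $h_k/h_{k-1}=Dg^{k-1}(\zeta)/Dg^k(\zeta)$ for some $\zeta\in[s_{k-1},s_k]$. By (\ref{Ereg}), $\log(h_kDg^k(s_k))$ then differs from its previous value by at most $(s_k-s_{k-1})/|Z^+|$. Put $\ell_k=Dg^k(\min Z^+)$ and $R_k=\sum_{0\leq i<k}(\ell_i\ell_{i+1})^{-1}$. Summing gives $e^{-2}\leq h_k\ell_k/h(z)\leq e^2$, and then (\ref{Eh}) gives
\begin{equation}\label{Es}
e^{-3}h(z)R_k\leq s_k-s_0\leq e^3h(z)R_k.
\end{equation}
The same bounds show, by induction on $k$, that $s_0,\dots,s_k$ do belong to $Z^+$ if $z$ is in the middle third and $e^3h(z)R_k\leq|Z^+|/3$.

Since $\ell_k\leq e/|Z^+|$, we have $R_k\to\infty$. Since $g^{-1}$ is $3$-Lipschitz, $R_{k+1}\leq10R_k$ for $k\geq1$. Let $z<z'$ be in the middle third of $Z^+$. If $\|h\|_{C^0}$ is small, there is $k$ with $|Z^+|/30\leq e^3h(z')R_k\leq|Z^+|/3$. The sequence of $z'$ stays in $Z^+$ up to time $k$. So does the sequence of $z$, because $g_1$ preserves the order. Applying (\ref{Es}) to $z$, we get
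$$h(z)\leq M_0\,h(z'),\qquad M_0=30e^6.$$
The same argument for $x\mapsto-g^{-1}(-x)$ gives $h(z')\leq M_0h(z)$ when $z<z'$ are in the middle third of $Z^-$.

Suppose now that such maps $g_1$ converge uniformly to $g$. By (\ref{Eh}), $h_{k-1}/h_k$ is the mean slope of $g$ on an interval that shrinks to $g^{k-1}(z)$. Hence $h(g_1^Qx_i)/h(x_i)\to1/Dg^Q(x_i)$. The inequalities
$$h(g_1^Qx_1)\leq M_0h(g_1^Qx_2),\qquad h(x_2)\leq M_0h(x_1)$$
then give $Dg^Q(x_2)\leq M_0^2Dg^Q(x_1)$. This is a contradiction if $M=M_0^2$. Conjugating by $x\mapsto-x$ and using $x_2,x_3$, we also exclude convergence from below.

An invariant curve that meets $\Gamma_g$ has the same rotation number, so it is $\Gamma_g$. The family of all $g_1>g$ with $\varphi_{g_1}=\varphi_g$ contains $g+1$, is equi-Lipschitz and is stable under $\min$. Its infimum $g_+$ is thus a uniform limit of members of the family, and $\varphi_{g_+}=\varphi_g$. We have just proved that $g_+\neq g$. So $g_+>g$, and the region between $\Gamma_g$ and $\Gamma_{g_+}$ is an instability zone. The argument below $\Gamma_g$ is the same.
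\end{proof}

\section{An example coming from the pendulum}\label{S2}

\subsection{Towers and configurations}\label{ss21}

Let $g\in\Hc$ be a $C^\infty$ diffeomorphism.

\begin{defin}
Let $P\geq2$ and $p$ be integers. A {\em tower} of type $(P,p)$ consists of a compact interval $B$ (the {\em base}), the {\em transition map} $G=(g^P-p)_{|B}$, the {\em top} $T=G(B)$, and real analytic functions $X_0,\dots,X_P$ of $(x,y)\in B\times T$ such that:
\begin{itemize}
\item $X_0=x$, $X_P=y+p$ and $X_j(x,Gx)=g^j(x)$;
\item $X_{j+1}+X_{j-1}=2X_j+\varphi_g(X_j)$ for $0<j<P$;
\item $\partial_1X_j>0$ for $j<P$, and $\partial_2X_j>0$ for $j>0$.
\end{itemize}
\end{defin}

The {\em floors} are the intervals $F_j=g^j(B)$, $0\leq j\leq P$. Those with $0<j<P$ are {\em inner}. By monotonicity, $X_j$ takes its values in $F_j$. The {\em rectangles} are the sets $F_j\times F_{j+1}$. We consider these objects up to integer translations, and we omit additive integers from the formulas.

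The {\em conductance} of the tower is $\gamma=\partial_2X_1$. The Wronskian of two solutions of the linearized recurrence is constant, so for $0\leq j<P$
\begin{equation}\label{EW}
\gamma=\partial_1X_j\,\partial_2X_{j+1}-\partial_1X_{j+1}\,\partial_2X_j=\partial_1X_{P-1}.
\end{equation}
Read backwards, the tower is a tower of type $(P,-p)$ for $g^{-1}$.

Put $\Lambda_n=2^{n^2}$ and $\Dc=\{u\in\mathbb C:|u|<10\}$. For a non-zero vector $v=(v^1,v^2)\in\R_+^2$, put $|v|=v^1+v^2$ and $\vartheta(v)=v^2/|v|$. Then
\begin{equation}\label{Eth}
|\vartheta(v+w)-\vartheta(v)|\leq|w|/|v|\qquad(v,w\in\R_+^2).
\end{equation}

\begin{defin}
Let $\omega$ be irrational. A {\em configuration of level $n$} for $(g,\omega)$ consists of two towers, indexed by $i=0,1$, and of an affine coordinate $u=(x-\bar x)/\sigma$ with $\Lambda_n^{-1}\leq|\sigma|\leq1/20$, such that the following holds in this coordinate. The sign of $\sigma$ is free.
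\begin{enumerate}
\item[(C1)] The ends of $B_0$ and $B_1$ are within $1/100$ of those of $[-5,1]$ and $[3,5]$. The maps $G_0$ and $G_1$ extend holomorphically to $\Dc$, where they are within $1/100$ of $u+4$ and $u-8$. Modulo $1$, the inner floors are pairwise disjoint and meet no base and no top.
\item[(C2)] The $X^i_j$ extend holomorphically to $\Dc^2$. Each first partial derivative that is not identically zero is positive at $(0,0)$, and its ratio to this value is within $1/n$ of $1$ on $\Dc^2$.
\item[(C3)] The numbers $c_i=\gamma_i(0,0)$ satisfy $c_i\leq2^{-n^3/3}$ and $\Lambda_n^{-1}\leq c_0/c_1\leq\Lambda_n$.
\item[(C4)] The numbers $e_i=P_i\omega-p_i$ have opposite signs, and $|e_0|<|e_1|$.
\item[(C5)] A rectangle $\Delta=F_j\times F_{j+1}$ of tower $0$ is {\em marked}. With $\vv_1=\partial_1(X^0_j,X^0_{j+1})$ and $\vv_2=\partial_2(X^0_j,X^0_{j+1})$, the value $\mu$ of $|\vv_2|/|\vv_1|$ at $(0,0)$ lies in $[\frac1{10}\Lambda_n^{-1},10\Lambda_n^{-1}]$.
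\end{enumerate}
\end{defin}

Thus $T_0$ is close to $[-1,5]$ and $T_1$ is close to $[-5,-3]$. The {\em cores} are the interval $Z^-=[\frac32,\frac52]$, which lies between the bases, and the interval $Z^+=[-\frac52,-\frac32]$, which lies between the tops. The {\em angle} of the configuration is
$$\delta=\min_{B_0\times T_0}|\vartheta(\vv_1)-\vartheta(\vv_2)|.$$
The vector formed by the width and the height of $\Delta$ is $\int_{B_0}(\vv_1+G_0'\vv_2)(x,G_0x)\,dx$. We denote its image under $\vartheta$ by $\vartheta(\Delta)$. By (C2), (C5) and (\ref{Eth}),
\begin{equation}\label{Esec}
\forall z\in B_0\times T_0,\qquad \vartheta(\Delta)=\vartheta(\vv_1(z))+O(1/n).
\end{equation}

The rest of this section proves the following statement.

\begin{prop}\label{P2}
Let $\omega>0$ be a small enough irrational number, $N=\lfloor1/\omega\rfloor$ and $n_0=\lceil2\log_2N\rceil$. There is a $C^\infty$ diffeomorphism $g\in\Hc$ such that:
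\begin{enumerate}
\item[(i)] $\|\varphi_g\|_{C^r}\leq C_r\omega^2|\log\omega|^8$ for all $r$;
\item[(ii)] $(g,\omega)$ has a configuration of level $n_0$ with $\delta\geq2^{2-n_0}$;
\item[(iii)] with $Q_0=P_0+P_1$, the graph of $g$ over $g^j(Z^-)$ avoids the rectangles for $0\leq j<Q_0$, and the $C^1$ distance on $Z^-$ between $g^{Q_0}$ and $u\mapsto u-4$ tends to $0$ with $\omega$.
\end{enumerate}
\end{prop}

\subsection{Explicit construction of a circle diffeomorphism}\label{ss22}

For $E>0$, let $\xi$ be the solution of
$$\dot\xi=\sqrt{E+\pi^{-2}\sin^2\pi\xi},\qquad\xi(0)=1/2.$$
It solves the pendulum equation $\ddot\xi=\frac1{2\pi}\sin2\pi\xi$, and $|\ddot\xi|\leq\dot\xi$. The time $\Theta$ such that $\xi(t+\Theta)=\xi(t)+1$ decreases from $+\infty$ to $0$ as $E$ increases, and $\Theta\leq C(1+|\log E|)$ for $E\leq1$. We choose $E$ such that $\Theta=(\log N)^4$. Then
\begin{equation}\label{EE}
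E\leq\exp\big(1-(\log N)^4/C\big).
\end{equation}

We take $p_0=p_1=1$ and choose $\{P_0,P_1\}=\{N,N+1\}$ so that (C4) holds. If $P_0=N+1$, we put $N'=N+\frac23$ and $\epsilon=1$. Otherwise we put $N'=N+\frac13$ and $\epsilon=-1$. We define
$$\nu=\Theta/N',\qquad g(\xi(t))=\xi(t+\nu).$$

Consider the solution of the pendulum equation with complex initial data $(x,v)$, where $|{\rm Im}\,x|\leq1$ and $v$ is bounded. The quantity $x(\nu)+x(-\nu)-2x$ is holomorphic and is $O(\nu^2)$. By reversibility it is even in $v$, hence holomorphic in $(x,v^2)$. Substituting $v^2=E+\pi^{-2}\sin^2\pi x$, we see that $\varphi_g$ is holomorphic and $O(\nu^2)$ on the strip $|{\rm Im}\,x|<1$, uniformly in $E\leq1$. This gives (i).

In the coordinate $s=12\epsilon t/\nu$, the map $g$ is the translation by $12\epsilon$, and $x\mapsto x+1$ is the translation by $12\epsilon N'$. We take $B_0=\{-5\leq s\leq1\}$ and $B_1=\{3\leq s\leq5\}$. Then $G_0(s)=s+4$ and $G_1(s)=s-8$. The floors $F^i_j$ with $j<P_i$ are disjoint modulo $1$, and the intervals that separate them are the $g^j(\{1<s<3\})$ with $0\leq j<Q_0$. Put $\bar x=1/2$ and $\sigma=\epsilon\nu\dot\xi(0)/12$. Then $u=s+O(\nu)$ on the complex disc $|s|<30$. This gives (C1) and (iii).

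\subsection{Some useful inequalities}\label{ss23}

It remains to construct the $X_j$. Fix $P\in\{N,N+1\}$, and put $x_j^*=\xi(j\nu)$ and $w_j=\dot\xi(j\nu)$. The sequence $w$ is a positive solution of
$$(Lv)_j:=(2+\varphi_g'(x_j^*))v_j-v_{j-1}-v_{j+1}=0.$$
Put $R_{jk}=\sum_{j\leq i<k}(w_iw_{i+1})^{-1}$. The solutions with boundary values $(1,0)$ and $(0,1)$ are
$$\alpha_j=\frac{w_jR_{jP}}{w_0R_{0P}},\qquad\beta_j=\frac{w_jR_{0j}}{w_PR_{0P}}.$$
Let $c=\beta_1=\alpha_{P-1}=(w_0w_PR_{0P})^{-1}$. The Green function of $L$ with zero boundary values is $\Gc_{jk}=\Gc_{kj}=\beta_j\alpha_k/c$ for $j\leq k$.

The speed $\dot\xi$ decreases on $[0,\Theta/2]$, increases on $[\Theta/2,\Theta]$, and changes by a factor at most $e^\nu$ in time $\nu$. Hence
\begin{equation}\label{EG}
\Gc_{kk}\leq w_k^2\min\{R_{0k},R_{kP}\}\leq CN,\qquad\sum_k\nu w_k\leq C,\qquad c\leq CE.
\end{equation}
Let $\varrho$ be one of $w,\alpha,\beta$. Since $\beta/\varrho$ is non-decreasing and $\alpha/\varrho$ is non-increasing, we have $\Gc_{jk}\varrho_k\leq\Gc_{kk}\varrho_j$. Therefore
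\begin{equation}\label{EG2}
\sum_k\Gc_{jk}\,\nu^3w_k\,\varrho_k\leq CN\nu^2\varrho_j,\qquad\text{and}\quad N\nu^2=o(1/n_0).
\end{equation}

Write $X_j=x_j^*+v_j$. The recurrence becomes
$$v=v_0\alpha+v_P\beta-\Gc\,\Nc(v),$$
where $\Nc_k(0)=0$ and $|\Nc_k'|\leq C\nu^3w_k$ on the disc of radius $3\nu w_k$. For boundary data in $\Dc^2$ we have $|v_0|\leq2\nu w_0$ and $|v_P|\leq2\nu w_P$, and $w_0\alpha+w_P\beta=w$. By (\ref{EG2}) with $\varrho=w$, the right-hand side is a contraction of the ball $\{|v_j|\leq3\nu w_j\}$ for the norm $\max|v_j|/w_j$. Its fixed point is holomorphic, and real for real data. The $g$-orbits of the points of the base lie in this ball, so $X_j(x,Gx)=g^j(x)$. Differentiating the equation and using (\ref{EG2}) with $\varrho=\alpha$ and $\varrho=\beta$, we get
$$\partial_1X_j=\alpha_j(1+O(N\nu^2)),\qquad\partial_2X_j=\beta_j(1+O(N\nu^2)).$$
So we have two towers, and (C2) holds. The two values of $c$ have a bounded ratio, so (\ref{EE}) and (\ref{EG}) give (C3).

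Now let $P=P_0$. The ratio $(\beta_j+\beta_{j+1})/(\alpha_j+\alpha_{j+1})$ is at most $c$ for $j=0$ and at least $1/c$ for $j=P-1$. Since $|\varphi_g'|\leq1$, it is multiplied by at most $16$ at each step. It therefore lies in $[\frac14\Lambda_{n_0}^{-1},4\Lambda_{n_0}^{-1}]$ for some $j\geq1$. We mark this rectangle, which gives (C5). Finally, by (\ref{EW}) and (\ref{EG}),
$$|\vartheta(\vv_1)-\vartheta(\vv_2)|=\frac{\gamma_0}{|\vv_1||\vv_2|}\geq\frac{c}{C\alpha_j\beta_j}=\frac1{C\Gc_{jj}}\geq\frac1{CN}\geq2^{2-n_0}.$$
Proposition \ref{P2} is proved.

\section{Modification of the example}\label{S3}

Fix once and for all a $C^\infty$ diffeomorphism $\chi$ of $[-\frac12,\frac12]$ that is the identity outside $[-\frac1{10},\frac1{10}]$, with $\chi(0)=0$ and $\chi'(0)=2M$. By translation we let it act on the core $Z^+$.

\begin{prop}\label{P3}
Let $n$ be larger than a universal constant, and let $(g,\omega)$ have a configuration of level $n$. There are a $C^\infty$ diffeomorphism $\tilde g\in\Hc$ and two new towers for $\tilde g$ which, read backwards, form a configuration of level $n+1$ for $(\tilde g^{-1},-\omega)$. Moreover, with everything read forwards:
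\begin{enumerate}
\item[(i)] $\|\varphi_{\tilde g}-\varphi_g\|_{C^r}\leq2^{C_rn^2-n^3/3}$ for all $r$.
\item[(ii)] The graphs of $g$ and $\tilde g$ agree outside the old rectangles. Each new tower starts and ends in $B_1\cap T_0$. It runs once through the old tower $1$, and then at least once through the old tower $0$. Each new floor is at most half as long as any old floor that contains it, and $\max|e_i|$ decreases.
\item[(iii)] The new marked rectangle $\tilde\Delta$ lies in $\Delta$, and
$$\tilde\delta\geq\delta-2^{-n},\qquad|\vartheta(\tilde\Delta)-\vartheta(\Delta)|\geq\delta-C/n.$$
\item[(iv)] Let $\tilde Z^-$ be the core between the new bases and $\tilde Z^+$ the core between the new tops. There are $Q^\pm\geq1$ such that $\tilde g^{\pm Q^\pm}$ maps $Z^\pm$ affinely onto $\tilde Z^\pm$, and $\tilde g^{\pm k}$ satisfies (\ref{Ereg}) on $Z^\pm$ for $0\leq k\leq Q^\pm$. The parts of the graph of $\tilde g$ used by these orbit segments avoid the new rectangles.
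\end{enumerate}
In (iv) we may ask instead that $\tilde g^{Q^+}$ be the affine map composed with $\chi$, if we give up (\ref{Ereg}) on $Z^+$.
\end{prop}

Throughout this section we work in the coordinate $u$. We write $\phi\sim\kappa$ for $\phi=\kappa(1+O(1/n))$.

\subsection{Changing the transition maps}\label{ss31}

Let $\tilde G_i:B_i\to T_i$ be $C^\infty$ diffeomorphisms equal to $G_i$ near the ends of $B_i$. The map $x\mapsto X^i_j(x,\tilde G_ix)$ is a diffeomorphism from $B_i$ onto $F^i_j$. We define
$$\tilde g\big(X^i_j(x,\tilde G_ix)\big)=X^i_{j+1}(x,\tilde G_ix)\qquad(x\in B_i,\ 0\leq j<P_i),$$
and $\tilde g=g$ outside these floors. This is a $C^\infty$ diffeomorphism with transition maps $\tilde G_i$, and its graph differs from that of $g$ only inside the rectangles.

The $X^i_j$ solve the recurrence, so $\psi:=\varphi_{\tilde g}-\varphi_g$ vanishes outside the bases and the tops. By (\ref{EW}),
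\begin{equation}\label{Epsi}
\psi(x)=\sum_{i=0,1}\left(\mathbf 1_{B_i}(x)\int_{G_ix}^{\tilde G_ix}\gamma_i(x,z)\,dz+\mathbf 1_{T_i}(x)\int_{G_i^{-1}x}^{\tilde G_i^{-1}x}\gamma_i(z,x)\,dz\right).
\end{equation}

Let $x\in T_i\cap B_0$, $x^-\in B_i$ and $x^+\in T_0$. Put
$$\Phi_i(x^-,x,x^+)=\int_0^{x^-}\gamma_i(z,x)\,dz+\int_0^{x^+}\gamma_0(x,z)\,dz.$$
Up to a function of $x$ alone, this is $X^i_{P_i-1}(x^-,x)+X^0_1(x,x^+)$. Hence the sequences $X^i(x^-,x)$ and $X^0(x,x^+)$ join into a solution of the recurrence of $\varphi_{\tilde g}$ if and only if
\begin{equation}\label{Eglue}
\Phi_i(x^-,x,x^+)=\Phi_i(\tilde G_i^{-1}x,x,\tilde G_0x).
\end{equation}

\subsection{Choice of the constants}\label{ss32}

Let $a=1+\lfloor|e_1/e_0|\rfloor\geq2$. The new towers will have the types $(P_1+mP_0,p_1+mp_0)$ with $m=a-1$ and $m=a$. The two numbers $e_1+me_0$ have opposite signs, and their absolute values are distinct and add up to $|e_0|$. Let $m_0$ be the value of $m$ that gives the smaller one. The corresponding tower will be the new tower $0$, so that (C4) will hold. We put $k_0=\lceil m_0/2\rceil$ and
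$$\lambda=\tfrac12\Lambda_{n+1}=4^n\Lambda_n,\qquad d=c_0(\lambda+\lambda^{-1}),\qquad d_1=2c_1\mu^{-1}\lambda^{m_0+2-2k_0}.$$
The last exponent is $1$ or $2$. So (C3) and (C5) give
\begin{equation}\label{Ed}
\tfrac15\lambda\max\{c_0,c_1\}\leq\tfrac15\lambda\Lambda_nc_1\leq d_1\leq\lambda^3c_1.
\end{equation}

\subsection{Estimation of the passages}\label{ss33}

The successive returns $u_0,\dots,u_{m+1}$ of a new orbit to the old bases will solve
\begin{align}
\Phi_1(u_0,u_1,u_2)&=d_1(u_1+4),\label{E1}\\
\Phi_0(u_{k-1},u_k,u_{k+1})&=d\,u_k\qquad(2\leq k\leq m).\label{Ek}
\end{align}
It is essential that the following estimates be uniform in $m$.

\begin{lem}
Let $m\geq1$ and $|x|,|y|<8$. The system (\ref{E1}), (\ref{Ek}) has a unique solution $u_k=U^m_k(x,y)$ with $u_0=x$, $u_{m+1}=y$, $|u_1+4|\leq1$ and $|u_k|\leq1$ for $2\leq k\leq m$. These inequalities hold with $O(1/\lambda)$ in place of $1$. The solution is holomorphic, it is real for real data, and
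\begin{gather*}
\partial_1U^m_k\sim\frac{c_1}{d_1}\lambda^{1-k}\quad(1\leq k\leq m),\\
\partial_2U^m_1\sim\frac{c_0}{d_1}\lambda^{1-m},\qquad\partial_2U^m_k\sim\lambda^{k-m-1}\quad(2\leq k\leq m+1).
\end{gather*}
The same holds for the system (\ref{Ek}) alone with $u_1=x$ and $u_{m+1}=y$. Its solution $V^m_k(x,y)$ satisfies $\partial_1V^m_k\sim\lambda^{1-k}$ for $1\leq k\leq m$, and $\partial_2V^m_k\sim\lambda^{k-m-1}$ for $2\leq k\leq m+1$.
\end{lem}

\begin{proof}
By (C2), (\ref{Ed}) and Cauchy's inequalities, $\Phi_1/d_1$, $\Phi_0/d$ and their first derivatives are $O(1/\lambda)$ on the domain considered. The contraction principle for the sup norm gives the solution.

Equation (\ref{Ek}) implies $|u_k|\leq2\lambda^{-1}(|u_{k-1}|+|u_{k+1}|)$, so that $\sum|u_k|=O(1)$. Put $\eta_k=(|u_{k-1}|+|u_k|+|u_{k+1}|)/n$. Then $\sum\eta_k=O(1/n)$. The derivatives of $\gamma_0$ are $O(c_0/n)$, so a partial derivative $v$ of the solution satisfies
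$$(\lambda+\lambda^{-1}+O(\eta_k))\,v_k=(1+O(\eta_k))\,v_{k-1}+(1+O(\eta_k))\,v_{k+1}\qquad(2\leq k\leq m).$$
Equation (\ref{E1}) gives $b\,v_1=b^-v_0+b^+v_2$ with $b\sim d_1$, $b^-\sim c_1$ and $b^+\sim c_0$.

For $v=\partial_1U^m$ we have $v_0=1$ and $v_{m+1}=0$. Solving downwards from $\rho_{m+1}=0$, we find $v_k=\rho_kv_{k-1}$ with $|\rho_k|\leq2/\lambda$ and
$$|\lambda\rho_k-1|\leq C\eta_k+2\lambda^{-2}|\lambda\rho_{k+1}-1|\qquad(2\leq k\leq m).$$
Hence $\sum_{k=2}^m|\lambda\rho_k-1|=O(1/n)$. Moreover $\rho_1\sim c_1/d_1$. Taking products gives the estimate of $\partial_1U^m_k$.

For $v=\partial_2U^m$ we have $v_0=0$ and $v_{m+1}=1$. Solving upwards, we find $v_k=\rho'_kv_{k+1}$, where $\rho'_1\sim c_0/d_1=O(1/\lambda)$ and
$$|\lambda\rho'_k-1|\leq C\eta_k+2\lambda^{-2}|\lambda\rho'_{k-1}-1|\qquad(2\leq k\leq m).$$
We conclude in the same way. For $V^m$ the proof is the same, with $v_1=1$ in the first case and $\rho_1'=0$ in the second.
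\end{proof}

\subsection{Explicit construction of the new transition maps}\label{ss34}

\paragraph{The new floors.}
Let $u'=2^n(u-4)$. We choose the new bases $L_0$ and $S_0$, and two translations $t_L$ and $t_S$. In the coordinate $u'$ they are:
$$\begin{array}{lllll}
\text{if }m_0=a:&L_0=[-5,1],&S_0=[3,5],&t_L=4,&t_S=-8;\\
\text{if }m_0=a-1:&L_0=[-5,-3],&S_0=[-1,5],&t_L=8,&t_S=-4.
\end{array}$$
We go back to the coordinate $u$. For $|x-4|<1$, put
\begin{align*}
l_k(x)&=U^a_k(x,x+t_L)&&(0\leq k\leq a+1),\\
s_k(x)&=U^{a-1}_k(x,x+t_S)&&(0\leq k\leq a).
\end{align*}
These maps are increasing on the reals. Let $L_k=l_k(L_0)$ and $S_k=s_k(S_0)$. The intervals $L_1,S_1$ are close to $-4$. The intervals $L_0,S_0,S_a,L_{a+1}$ are close to $4$. All the others are close to $0$.

Write $U=U^{a-1}$ and $V=V^{a-1}$. The uniqueness in the lemma gives
\begin{equation}\label{Eun}
\begin{array}{lll}
l_k=U_k(l_0,l_a),&s_k=U_k(s_0,s_a)&(0\leq k\leq a),\\
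s_k=V_k(s_1,s_a),&l_{k+1}=V_k(l_2,l_{a+1})&(1\leq k\leq a).
\end{array}
\end{equation}
We have $L_0<S_0$, $L_a<S_a$, $S_1<L_2$ and $S_a<L_{a+1}$. As $U_k$ and $V_k$ are monotone in both variables, it follows that
$$L_1<S_1<L_2<S_2<\dots<L_a<S_a<L_{a+1}.$$
Let $Y_k$ be the interval between $L_k$ and $S_k$, for $0\leq k\leq a$. Let $W_k$ be the interval between $S_k$ and $L_{k+1}$, for $1\leq k\leq a$. Then $Z^-\subset Y_a$ and $Z^+\subset W_1$. The new cores $\tilde Z^-$ and $\tilde Z^+$ are the middle halves of $Y_0$ and $W_a$.

\paragraph{Tame maps.}
We call a function {\em tame} if, for every $r$, its $C^r$ norm is at most $2^{C_rn^2}$. A diffeomorphism between intervals is tame if both it and its inverse are. Compositions of tame maps are tame.

By Cauchy's inequalities, the $U_k$, $V_k$, $G_i^{\pm1}$ and $\gamma_i/c_i$ are tame on the real sets where we use them. The derivatives of $l_1,l_2,l_a,s_1$ lie between $\lambda^{-5}$ and $3$, by the lemma and (\ref{Ed}). So these four maps are tame diffeomorphisms on $[\frac72,\frac92]$.

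We shall interpolate as follows. Let $h_0$ and $h_1$ be increasing tame diffeomorphisms defined on $2^{-Cn^2}$-neighborhoods of $x_0$ and $x_1$. Suppose that $x_1-x_0$ and $h_1(x_1)-h_0(x_0)$ lie in $[2^{-Cn^2},10]$. Then some tame diffeomorphism on $[x_0,x_1]$ equals $h_i$ near $x_i$. Indeed, take its derivative to be $\chi_0h_0'+\chi_1h_1'+\kappa(1-\chi_0-\chi_1)$, where $\chi_i$ is a cut-off of width $2^{-C'n^2}$ at $x_i$. For $C'$ large, the first two terms supply less than half of the required integral. The constant $\kappa$ that supplies the rest is then positive, with $|\log\kappa|=O(n^2)$.

In this way we choose two tame diffeomorphisms:
\begin{itemize}
\item $H_-:Y_0\to Y_a$ equals $l_a$ near the left end and $s_a$ near the right end, and maps $\tilde Z^-$ affinely onto $Z^-$;
\item $H_+:W_1\to W_a$ equals $s_a\circ s_1^{-1}$ near the left end and $l_{a+1}\circ l_2^{-1}$ near the right end, and maps $Z^+$ affinely onto $\tilde Z^+$.
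\end{itemize}
For the last assertion of proposition \ref{P3}, we precompose $H_+$ with $\chi$ on $Z^+$.

\paragraph{The maps $\tilde G_i$.}
We write $\tilde G$ for $\tilde G_0$ on $B_0$ and for $\tilde G_1$ on $B_1$. It is defined by
$$\begin{array}{lll}
l_k(x)\mapsto l_{k+1}(x)&(x\in L_0,\ 0\leq k\leq a)&\text{on }L_k,\\
s_k(x)\mapsto s_{k+1}(x)&(x\in S_0,\ 0\leq k<a)&\text{on }S_k,\\
U_k(x,H_-x)\mapsto U_{k+1}(x,H_-x)&(x\in Y_0,\ 0\leq k<a)&\text{on }Y_k,\\
V_k(x,H_+x)\mapsto V_{k+1}(x,H_+x)&(x\in W_1,\ 1\leq k<a)&\text{on }W_k.
\end{array}$$
All these parametrizations have a positive derivative. By (\ref{Eun}) and the choice of $H_\pm$, two formulas agree near each point where their intervals meet.

So $\tilde G$ is a smooth increasing diffeomorphism from the convex hull of $L_1\cup L_a$ onto that of $L_2\cup L_{a+1}$, and from the convex hull of $L_0\cup S_0$ onto that of $L_1\cup S_1$. There remain four {\em margins}, one at each end of $B_0$ and of $B_1$. They and their intended images have lengths close to $1$. At their inner ends $\tilde G$ is given by $l_2\circ l_1^{-1}$, $l_{a+1}\circ l_a^{-1}$, $l_1$ and $s_1$, which are tame. On each margin we interpolate tamely between this map and $G_i$. Subsection \ref{ss31} now defines $\tilde g$.

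\subsection{Regularity of the modification}\label{ss35}

Let $J_1$ be the convex hull of $L_1\cup S_1$, and let $J_0$ be that of $L_2\cup L_a$. Then $J_i\subset T_i\cap B_0$. By construction,
\begin{equation}\label{EJ}
\Phi_i(\tilde G_i^{-1}x,x,\tilde G_0x)=
\begin{cases}d_1(x+4)&\text{if }i=1\text{ and }x\in J_1,\\ d\,x&\text{if }i=0\text{ and }x\in J_0.\end{cases}
\end{equation}
On $J_i$, formula (\ref{Epsi}) therefore says that $\psi(x)$ is this affine function minus $\Phi_i(G_i^{-1}x,x,G_0x)$. By (\ref{Ed}), $\psi/\max\{c_0,c_1\}$ is tame on $J_0\cup J_1$.

Outside $J_0\cup J_1$, we need $\tilde G$ only on the margins and on $L_0,Y_0,S_0,W_1$. We need $\tilde G^{-1}$ only on the images of the margins and on $Y_a,S_a,W_a,L_{a+1}$. On each of these intervals the map is either an interpolation, or one of the $U^m_k$, $V_k$ composed with translations or with $H_\pm^{\pm1}$. For example, $\tilde G^{-1}(y)=U_{a-1}(H_-^{-1}y,y)$ on $Y_a$. So these maps are tame, and by (\ref{Epsi}) the function $\psi/\max\{c_0,c_1\}$ is tame everywhere.

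Going back to the coordinate $x$ multiplies the $C^r$ norm by at most $\Lambda_n^r$. With (C3), this proves (i).

\subsection{The new towers}\label{ss36}

The new bases are $L_0$ (for $m=a$) and $S_0$ (for $m=a-1$). The new functions $\tilde X_t(x,y)$ are obtained by concatenating the sequences
$$X^1(U^m_0,U^m_1),\quad X^0(U^m_1,U^m_2),\quad\dots,\quad X^0(U^m_m,U^m_{m+1}).$$
By monotonicity, $U^m_k(x,y)$ belongs to $L_k$ or $S_k$ when $x$ is in the base and $y$ is in the top. By (\ref{Eglue}) and (\ref{EJ}), the $\tilde X_t$ then solve the recurrence of $\varphi_{\tilde g}$. The chain rule gives the signs of their derivatives. Thus we have two towers for $\tilde g$, and their transition maps are the translations $t_L$ and $t_S$.

\paragraph{Conditions (C1) to (C4).}
Once the towers are read backwards, the bases and tops have the positions required by (C1) in one of the coordinates $\pm u'$. The new scale is $2^{-n}|\sigma|\geq\Lambda_{n+1}^{-1}$. The inner floors are disjoint, and avoid the new bases and tops, because of the order of the $L_k$ and $S_k$ and of the old condition (C1).

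The new bidisc has center $(4,4)$ and radius $10\cdot2^{-n}$. On it, each $U^m_k$ varies by $O(2^{-n})$. By Cauchy's inequalities, each non-zero derivative $\partial_lU^m_k$ or $\partial_lX^i_j(U^m_k,U^m_{k+1})$ equals its positive central value times $1+O(2^{-n})$. The same then holds for the derivatives of $\tilde X_t$, which are sums of at most two products of such terms. This gives (C2).

The new conductances are $\gamma_1\,\partial_2U^m_1\sim c_0c_1d_1^{-1}\lambda^{1-m}$. Their ratio is $\sim\lambda$, and by (\ref{Ed}) they are at most $c_0/\lambda\leq2^{-(n+1)^3/3}$. This gives (C3). Condition (C4) was arranged in subsection \ref{ss32}.

Since the new bases have length $O(2^{-n})$ and $|\partial_lU^m_k|\leq2$, each $L_k$ and $S_k$ has length $O(2^{-n})$. By the old condition (C2), each new floor is then $O(2^{-n})$ times as long as an old floor that contains it. So (ii) holds.

\paragraph{The marked rectangle.}
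In the tower with $m=m_0$, consider the passage from $U^m_k$ to $U^m_{k+1}$ with $k=k_0$. It runs through the old tower $0$, and we mark its rectangle that lies in $\Delta$. The corresponding vectors are
$$\tilde\vv_l=\partial_lU^m_k\,\vv_1+\partial_lU^m_{k+1}\,\vv_2\qquad(l=1,2),$$
where $\vv_1$ and $\vv_2$ are evaluated at $(U^m_k,U^m_{k+1})$. By the lemma and (\ref{Ed}), the ratios $\partial_1U^m_{k+1}/\partial_1U^m_k$ and $\partial_2U^m_k/\partial_2U^m_{k+1}$ are $O(1/\lambda)$. Also $|\vv_2|/|\vv_1|\sim\mu$, and $1/(\lambda\mu)=O(4^{-n})$. So in $\tilde\vv_l$ the term containing $\vv_l$ dominates the other one, up to a relative error $O(4^{-n})$. By (\ref{Eth}),
\begin{equation}\label{Edir}
\vartheta(\tilde\vv_l)=\vartheta(\vv_l)+O(4^{-n}).
\end{equation}
The choice of $d_1$ gives
$$\frac{|\tilde\vv_2|}{|\tilde\vv_1|}\sim\mu\,\frac{d_1}{c_1}\,\lambda^{2k_0-m_0-1}=2\lambda=\Lambda_{n+1}.$$

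Reading the tower backwards exchanges $\tilde\vv_1$ and $\tilde\vv_2$, and replaces $\vartheta$ by $1-\vartheta$. So (C5) holds at level $n+1$, and (\ref{Edir}) gives $\tilde\delta\geq\delta-2^{-n}$. Applied to the new configuration, (\ref{Esec}) says that $\vartheta(\tilde\Delta)=\vartheta(\tilde\vv_2)+O(1/n)$. Hence, at a common point of $B_0\times T_0$,
$$\vartheta(\Delta)=\vartheta(\vv_1)+O(1/n),\qquad\vartheta(\tilde\Delta)=\vartheta(\vv_2)+O(1/n).$$
This proves (iii).

\paragraph{The cores.}
Until it reaches $\tilde Z^+$, the forward orbit of $x\in Z^+$ consists of the points
$$X^0_j\big(V_k(x,H_+x),V_{k+1}(x,H_+x)\big).$$
Replace $H_+$ by the affine map with which it agrees on $Z^+$. These functions then extend holomorphically to the disc $|x+2|<1$, where their derivatives are $\sim$ positive constants. Cauchy's inequalities give (\ref{Ereg}). The orbit runs over the intervals $W_k$, so it avoids the new rectangles. The backward orbit of $Z^-$ is treated in the same way, with $U_k$, $H_-^{-1}$ and $Y_k$. This proves (iv), and proposition \ref{P3}.

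\section{The limit map: proof of the theorems}\label{S4}

\subsection{Proof of theorem \ref{T2}}\label{ss41}

Let $g_{n_0}$ be given by proposition \ref{P2}. We apply proposition \ref{P3} repeatedly, alternately to $g_n$ and to $g_n^{-1}$, and we use $\chi$ at the first step only. We obtain diffeomorphisms $g_n$, $n\geq n_0$, each with two towers of level $n$, which we read forwards. Since
$$\sum_{n\geq n_0}2^{C_rn^2-n^3/3}\leq C_r2^{-n_0}\leq C_rN^{-2},$$
the $\varphi_{g_n}$ converge in $C^\infty$ to a function $\varphi$ with $\|\varphi\|_{C^r}\leq C_r\omega^2|\log\omega|^8$. In particular $|\varphi'|\leq1$ if $\omega_0$ is small.

By (ii), the rectangles are nested and their diameters tend to $0$. So the maps $g_n^{\pm1}$ converge uniformly to $g^{\pm1}$ for some $g\in\Hc$, and $\varphi_g=\varphi$. The graph of $g$ agrees with that of $g_n$ outside the rectangles of level $n$, and it joins two opposite corners of each of these rectangles. We take $\Gamma=\Gamma_g$.

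\paragraph{The dynamics on $\Gamma$.}
Let $K_n\subset\T$ be the union of the floors of level $n$, and let $K=\bigcap K_n$. This is a non-empty compact set, different from $\T$, and $g$ is $C^\infty$ outside it. A floor of level $n+1$ lies either in an inner floor of level $n$, or in both a base and a top of level $n$. Hence $g^{\pm1}(K_{n+1})\subset K_n$, and $K$ is invariant.

For the same reason, an orbit in $K$ is a succession of complete passages through the towers of level $n$. So the rotation number of $g$ lies between the two fractions $p_i/P_i$ of level $n$. The $e_i$ are bounded and the $P_i$ tend to infinity, so the rotation number is $\omega$. As $K\neq\T$, the map $g$ is a Denjoy counter-example.

A passage through a tower of level $n+1$ meets every floor of level $n$. Therefore every orbit in $K$ is dense in $K$, and $K$ is the minimal Cantor set.

\paragraph{Non-differentiability.}
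The marked rectangles $\Delta_n$ shrink to a point $(x_*,g(x_*))$ with $x_*\in K$. By (iii), their angles satisfy
$$\delta_n\geq2^{2-n_0}-\sum_{k\geq n_0}2^{-k}=2^{1-n_0},$$
and so the sequence $\vartheta(\Delta_n)$ does not converge. The diagonals of the $\Delta_n$ are chords of the graph of $g$ over intervals that contain $x_*$ and shrink to it. If $g$ were differentiable at $x_*$, their slopes would converge, and so would $\vartheta(\Delta_n)$. Hence $g$ is not differentiable at $x_*$.

The map $g$ is bi-Lipschitz and $g+g^{-1}$ is smooth. So $g$ is differentiable at $x$ if and only if it is differentiable at $g(x)$. It is thus non-differentiable along the whole orbit of $x_*$, which is dense in $K$.

\paragraph{The instability zones.}
The orbit segments of (iv) are never modified later. They join successive cores by affine maps, and (\ref{Ereg}) is invariant under affine changes of the variable. So the core $Z^-$ of level $n_0$ is regular for $g^{-1}$, and the core $\tilde Z^+$ of level $n_0+1$ is regular for $g$.

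Let $x_1<x_2<x_3$ be the points of $Z^-$ that $g^{Q_0}$ sends to the points with $u=-2$ and $u=-2\pm\frac18$. Let $Q=Q_0+Q^+$, where $Q^+$ comes from the first step. Near these points, $g^Q$ is the composition of $g^{Q_0}$, of $\chi$ and of an affine map. By proposition \ref{P2}(iii), the hypotheses of proposition \ref{P1} hold if $\omega_0$ is small. Theorem \ref{T2} is proved.

\subsection{Proof of theorem \ref{T1}}

Since $r<2\tau(\omega)+1$, there is $\tau\geq1$ with $r<2\tau+1$ such that $|q\omega-p|<q^{-\tau}$ has infinitely many solutions. The conjugacy $(\theta,y)\mapsto(-\theta,-y)$ preserves $f_0$ and changes the sign of the rotation numbers. We may therefore assume that $\Omega=q\omega-p>0$ for infinitely many of these solutions.

For $q$ large, let $\hat g$ be the map of subsection \ref{ss41} with rotation number $\Omega$, and put
$$g(x)=\frac{\hat g(qx)+p}{q},\qquad\text{so that}\qquad\varphi_g(x)=\frac1q\,\varphi_{\hat g}(qx).$$
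The rotation number of $g$ is $\omega$, and
$$\|\varphi_g\|_{C^r}\leq C_r\,q^{r-1}\,\Omega^2|\log\Omega|^8.$$
This tends to $0$ as $q\to\infty$, because $\Omega<q^{-\tau}$ and $r-1<2\tau$.

The minimal set of $g$ is unique, hence invariant under the translation by $1/q$. It is therefore the preimage of the minimal set of $\hat g$ under $x\mapsto qx$. So $g$ is a Denjoy counter-example, it is smooth outside its minimal set, and it is non-differentiable on a dense subset of this set.

Finally, $g^k(x)=(\hat g^k(qx)+kp)/q$ and $|\varphi_g'|\leq1$. The hypotheses of proposition \ref{P1} thus pass from $\hat g$ to $g$, after the intervals and the points are rescaled and translated. The map $f=f_{\varphi_g}$ and the curve $\Gamma=\Gamma_g$ have all the required properties. \qed

\begin{thebibliography}{Ma2}

\bibitem[Ar1]{Ar1} M.-C.~Arnaud, {\em A nondifferentiable essential irrational invariant curve for a $C^1$ symplectic twist map}, J. Mod. Dyn. 5 (2011), 583--591.

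\bibitem[Ar2]{Ar2} M.-C.~Arnaud, {\em Boundaries of instability zones for symplectic twist maps}, J. Inst. Math. Jussieu 13 (2014), 19--41; arXiv:1204.5893.

\bibitem[AA]{AA} S.~Aubry and G.~Abramovici, {\em Chaotic trajectories in the standard map. The concept of anti-integrability}, Physica D 43 (1990), 199--219.

\bibitem[AF]{AF} A.~Avila and B.~Fayad, {\em Non-differentiable irrational curves for $C^1$ twist map}, Ergodic Theory Dynam. Systems 42 (2022), 491--499.

\bibitem[Bi1]{Bi1} G.~D.~Birkhoff, {\em Surface transformations and their dynamical applications}, Acta Math. 43 (1920), 1--119.

\bibitem[Bi2]{Bi2} G.~D.~Birkhoff, {\em Sur l'existence de r\'egions d'instabilit\'e en Dynamique}, Ann. Inst. H. Poincar\'e 2 (1932), 369--386.

\bibitem[FK]{FK} B.~Fayad and R.~Krikorian, {\em Some questions around quasi-periodic dynamics}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro, 2018.

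\bibitem[He1]{He1} M.~Herman, {\em Sur les courbes invariantes par les diff\'eomorphismes de l'anneau}, vol.~1, Ast\'erisque 103--104 (1983).

\bibitem[He2]{He2} M.~Herman, {\em Sur les courbes invariantes par les diff\'eomorphismes de l'anneau}, vol.~2, Ast\'erisque 144 (1986).

\bibitem[KK]{KK} A.~Katok and R.~Krikorian, {\em On the accumulation of separatrices by invariant circles}, Ergodic Theory Dynam. Systems 42 (2022); arXiv:2109.10137.

\bibitem[Ma1]{Ma1} J.~N.~Mather, {\em Destruction of invariant circles}, Ergodic Theory Dynam. Systems 8* (1988), 199--214.

\bibitem[Ma2]{Ma2} J.~N.~Mather, {\em Variational construction of orbits of twist diffeomorphisms}, J. Amer. Math. Soc. 4 (1991), 207--263.

\bibitem[Ru]{Ru} H.~R\"ussmann, {\em On the existence of invariant curves of twist mappings of an annulus}, in Geometric Dynamics, Lecture Notes in Math. 1007, Springer (1983), 677--718.

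\bibitem[W1]{W1} L.~Wang, {\em Nondifferentiability on irrational invariant graphs of smooth area-preserving twist maps}, arXiv:2611.16294 (2026).

\bibitem[W2]{W2} L.~Wang, {\em Jacobi fields and Denjoy dynamics on Aubry--Mather sets}, arXiv:2612.10294 (2026).

\end{thebibliography}
\end{document}
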